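\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\mom{\mathbf{c}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thmy}{Theorem}
\renewcommand{\thethmy}{\Alph{thmy}}
\newtheorem{cory}[thmy]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Seifert manifolds without conjugate points]{Seifert manifolds without conjugate points are locally products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that a closed Riemannian three-manifold without conjugate points whose fundamental group has an infinite cyclic normal subgroup is locally the product of a surface and a line. This carries the rigidity found by Hopf and by Burago and Ivanov for tori over to all Seifert manifolds. It is deduced from a description of the geodesic flow which is also valid for reversible Finsler metrics, where no splitting holds: the flow has a continuous first integral, the distribution of this integral satisfies a Duistermaat--Heckman identity, and the marked length spectrum determines the volume.
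\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Much of the theory of manifolds without conjugate points is an attempt to decide which theorems about nonpositive curvature need no curvature at all. On the hyperbolic side the attempt has been very successful, starting with Morse \cite{Mor}. The obstacle there is the presence of \emph{strips}, that is, families of geodesics which stay at bounded distance from each other. Gelfert and Ruggiero \cite{GR} collapsed the strips of a higher genus surface without focal points and obtained an expansive model of its geodesic flow, and with it a unique measure of maximal entropy. For later work without conjugate points see \cite{CKW,MR}. These arguments succeed because strips are rare, so that their geometry can be ignored. That geometry is indeed poorly understood: Burns \cite{Bur} showed that a strip need not be flat.

At the other extreme, the fundamental group can force every geodesic to lie in a strip. One then expects the metric to be rigid. The model is the theorem of Hopf \cite{Hop} and of Burago and Ivanov \cite{BI} that a Riemannian torus without conjugate points is flat. In nonpositive curvature this is a special case of the \emph{center theorem}: a central element of the fundamental group translates a Euclidean factor of the universal covering \cite{Wol,LY}. O'Sullivan \cite{OS} extended the center theorem to manifolds without focal points.

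Without conjugate points, the corresponding virtual splitting of the \emph{group} is due to Croke and Schroeder \cite{CS} and to Ivanov and Kapovitch \cite{IK}. Whether the \emph{metric} splits is discussed in \cite[Section 6]{Dib}, where there are conditional results. The first case beyond tori, usually attributed to Burago and Kleiner, is the product of a higher genus surface with a circle. We prove the center theorem in dimension three.

\begin{thmy}\label{thmA}
Let $M$ be a $C^\infty$ closed connected Riemannian three-manifold without conjugate points. Assume that $\pi_1(M)$ has an infinite cyclic normal subgroup, as is the case if $M$ is Seifert fibered.

Then the universal covering of $M$ is isometric to $S\times\bR$, where $S$ is a surface without conjugate points, and the normal subgroup acts by translations of the second factor.
\end{thmy}

So every geodesic of the universal covering lies in a flat plane, although $S$ may have focal points and non-flat strips. The theorem is of a global nature. A warped product $dt^2+a(t)^2g_\Sigma$, with $a$ periodic and $g_\Sigma$ hyperbolic, has no conjugate points along any geodesic close to the $t$-direction, so no argument confined to such geodesics can prove it. The conclusion also contrasts with the case of several Seifert pieces: there is a graph manifold with a metric without conjugate points but with no metric of nonpositive curvature \cite{OAI}.

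The splitting for $\Sigma\times S^1$, to which Theorem~\ref{thmA} reduces on a finite cover, has been asserted in a preprint of Tchuiaga \cite{Tch}. We have not checked the argument of that preprint and make no use of it. We derive Theorem~\ref{thmA} from the following result, which goes beyond any splitting statement. It applies to Finsler metrics, and these need not split, because a product can be deformed by local symplectic changes of coordinates.

\begin{thmy}\label{thmB}
Let $\Sigma$ be a closed orientable surface of genus greater than one. Let $M=\Sigma\times S^1$ carry a $C^\infty$ reversible Finsler metric without conjugate points, scaled so that the shortest loops homotopic to the circle factor have length one. These loops foliate $M$. Let $Z$ be their unit tangent field, $p\colon T_1M\to[-1,1]$ the $1$-form dual to $Z$, and $m$ the Liouville measure.

There is a continuous flow-invariant function $\mom\colon T_1M\to[-1,1]$, equal to $\pm1$ exactly at $\pm Z$, such that the following hold.
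\begin{enumerate}
\item[(i)] The geodesic of each $v\in T_1\tilde M$, $v\ne\pm Z$, has an endpoint $v^+$ in the circle at infinity of $\Sigma$. On each unit sphere with $\pm Z$ removed, $v\mapsto(v^+,\mom(v))$ is a homeomorphism onto $S^1\times(-1,1)$. The vectors with given $(v^+,\mom(v))$ form the gradient of a $C^{1,1}$ function.
\item[(ii)] For every $\Psi\in C^1([-1,1])$,
\[
 \int_{T_1M}\Psi'(\mom)\,(1-\mom p)\,dm=2\int_{T_1M}\Psi(\mom)\,p\,dm .
\]
\item[(iii)] The volume $m(T_1M)$ is determined by the marked length spectrum.
\end{enumerate}
\end{thmy}

Theorem~\ref{thmA} reduces questions about these manifolds to questions about surfaces. Here are two examples.

\begin{cory}\label{corC}
Consider Riemannian metrics without conjugate points on $\Sigma\times S^1$, with $\Sigma$ as above.
\begin{enumerate}
\item[(i)] The measures of maximal entropy are carried by the vectors orthogonal to $Z$. They are the invariant lifts of the unique measure of maximal entropy of the base surface.
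\item[(ii)] Two such metrics with the same marked length spectrum are isometric, provided that one of them has nonpositive curvature.
\end{enumerate}
\end{cory}

The function $\mom$, which we call the \emph{momentum}, is the cohomology class for which a geodesic is minimizing in the sense of Mather \cite{Mat}. Item (i) of Theorem~\ref{thmB} is an analogue of the foliation found for tori by Heber \cite{Heb}. It is obtained by closing up strips and applying a Sard type lemma (Section~\ref{sec:strips}). If $\mom$ were smooth, it would generate a Hamiltonian circle action, and item (ii) would be a formula of Duistermaat--Heckman type \cite{DH}. In the Riemannian case $p$ is uniformly distributed. Item (ii) then forces the moments of $\mom$ to grow too fast for a function bounded by one, unless $\mom=p$ (Section~\ref{sec:law}). This gives Theorem~\ref{thmA}.

The difficulty is that $\mom$ is only continuous. The same difficulty led Croke and Kleiner \cite{CK} to a Lipschitz hypothesis in their approach to tori. We show that the level curves of $\mom$ in the unit spheres are just regular enough for Stokes' theorem (Section~\ref{sec:levels}). We have no such control in the transverse direction. There we use distance functions from faraway curves, and show that the resulting error grows sublinearly and so disappears on the compact quotient (Section~\ref{sec:flux}). These steps use that $\dim M=3$, and we do not settle the center theorem in higher dimensions.

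\section{Preliminaries}

\noindent\emph{Standing assumption.} Until Section~\ref{sec:end}, $M$ is as in Theorem~\ref{thmB}. The reader interested only in Theorem~\ref{thmA} may take the metric to be Riemannian.
\medskip

Let $\Gamma$ be the group of deck transformations of $\tilde M$. Geodesics have unit speed, and $\gamma_v$ is the one tangent to $v$. Any two points $x,x'\in\tilde M$ are joined by a unique geodesic segment $[x,x']$, and the distance $d$ is smooth off the diagonal. We identify the unit sphere $S_x\subset T_x\tilde M$ with the unit cotangent sphere by duality. In particular, a function with unit differential has a gradient.

\subsection{Axes}
For $h\in\Gamma\setminus\{1\}$ let $d_h(x)=d(x,hx)$ and $\ell(h)=\lim_n d(x,h^nx)/n$. The next lemma is due to Croke and Schroeder \cite{CS}; see also \cite[Section 2]{IK}.

\begin{lemma}\label{lem:axes}
The minimum of $d_h$ is $\ell(h)$. Every critical point of $d_h$ is a minimum and lies on an axis of $h$. For $a>\ell(h)$ the set $\{d_h<a\}$ is path connected.
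\end{lemma}

\begin{proof}
By the first variation formula, critical points lie on axes. Since geodesics minimize, every critical value equals $\ell(h)$. The function $d_h$ is proper modulo the centralizer of $h$. So it attains its minimum, and its negative gradient flow, for an auxiliary Riemannian metric on $M$, pushes any path into $\{d_h<a\}$.
\end{proof}

\subsection{The central direction}\label{sec:central}
Let $z\in\Gamma$ be the class of the circle factor, so that $\ell(z)=1$. Since $\ell$ is homogeneous and subadditive on commuting elements, $k\mapsto\ell(hz^k)$ is convex for every $h$.

The function $d_z$ is $\Gamma$-invariant. It therefore has a maximum and is constant by Lemma~\ref{lem:axes}. Thus the axes of $z$ are the orbits of a smooth $\Gamma$-invariant unit field $Z$. Let $-t$ be the Busemann function of one of them. Then $t$ is $1$-Lipschitz and $t\circ z=t+1$, so $t$ increases at unit speed along every axis. Hence $dt$ is dual to $Z$, that is, $p=dt$. For $h\in\Gamma$ we write $t(h)$ for the constant $t\circ h-t$.

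We obtain coordinates $x=(y,t)$ on $\tilde M=B\times\bR$, where $B$ is the space of axes and $Z=\partial_t$. Put
\[
 X=\tilde M/\langle z\rangle=B\times\bR/\bZ,\qquad G=\Gamma/\langle z\rangle .
\]
The surface group $G$ acts freely, properly and cocompactly on $B$, and we identify $B$ equivariantly with the hyperbolic plane. We write $d_B$ for the hyperbolic distance, $[y,\xi)$ for the hyperbolic ray from $y$ to $\xi\in\partial B$, and $(\xi|\xi')_y$ for the Gromov product. These notions are applied to points of $\tilde M$ through their projections.

The letter $C$ denotes constants which may change from line to line. They are uniform as long as the periods and momenta defined below stay in a compact subset of $(-1,1)$.

\section{The geometry of strips}\label{sec:strips}

\subsection{The momentum}

\begin{definition}
A \emph{function of period $c$} is a $1$-Lipschitz function $f\colon\tilde M\to\bR$ with $f\circ z=f+c$. The \emph{$f$-defect} of a curve is its length minus the increment of $f$ along it. If the defect is zero, $f$ \emph{calibrates} the curve. A complete geodesic \emph{has momentum $c$} if it is calibrated by a function of period $c$. The momentum of a segment or a ray is that of its complete extension.
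\end{definition}

The defect is nonnegative and additive. A geodesic $\gamma$ has momentum $c$ if, and only if,
\begin{equation}\label{eq:mom}
 d(\gamma(s),z^k\gamma(s'))\ge s'-s+ck\qquad\text{for all }s<s'\text{ and }k\in\bZ .
\end{equation}
Necessity is clear. Conversely, \eqref{eq:mom} implies that
\begin{equation}\label{eq:sup}
 f_\gamma(x)=\sup_{s,k}\big(s+ck-d(x,z^k\gamma(s))\big)
\end{equation}
is a function of period $c$ with $f_\gamma(\gamma(s))=s$, because the expression in brackets is nondecreasing in $s$.

\begin{lemma}\label{lem:exists}
Every geodesic has a momentum in $[-1,1]$. A geodesic has momentum $\pm1$ exactly when it is tangent to $\pm Z$, and then it has no other momentum.
\end{lemma}

\begin{proof}
Condition \eqref{eq:mom} is closed and recurrent vectors are dense in $T_1M$, so we may assume that $\gamma$ projects to a recurrent geodesic. Consider the pairs $(k,e)$ with $e=d(\gamma(s),z^k\gamma(s'))-(s'-s)$ for some $s<s'$. Note that $|e|\le|k|$. By recurrence, and because $z$ is central, each pair is realized up to an arbitrarily small error on arbitrarily late time intervals.

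Take pairs $(k,e)$ and $(k',e')$ with $k'<0<k$. Concatenating $|k'|$ detours of the first kind and $k$ of the second gives a curve with both ends on $\gamma$. As $\gamma$ minimizes, $|k'|e+ke'\ge0$, that is, $e'/k'\le e/k$. Any $c$ between $\sup e'/k'$ and $\inf e/k$ satisfies \eqref{eq:mom}.

A function of period $\pm1$ calibrates all orbits of $\pm Z$, so it equals $\pm t$ up to a constant. A function which calibrates one such orbit has period $\pm1$.
\end{proof}

If $f$ has period $c\in(-1,1)$, then $f-ct$ is a Lipschitz function on $X$. Hence a curve from $x$ to $x'$ with defect $D$ has length at most $C(d_B(x,x')+D+1)$. So \emph{curves of bounded defect project to uniform quasi-geodesics of $B$}. By the Morse lemma they stay uniformly close to hyperbolic geodesics. In particular, each $v\ne\pm Z$ has an endpoint $v^+\in\partial B$, which depends continuously on $v$.

For $|c|<1$ we also use the nonsymmetric distance on $X$ given by
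\[
 D_c(x,x')=\min_{k\in\bZ}\Big(d(x,z^kx')-c\big(t(z^kx')-t(x)\big)\Big)\ge d_B(x,x')/C .
\]
The function $D_c(x,\cdot)+ct$ has period $c$ and calibrates the segments which realize the minimum. By the Morse lemma, if $x'$ is at bounded distance from the hyperbolic segment joining $x$ to $x''$, then
\begin{equation}\label{eq:add}
 D_c(x,x'')=D_c(x,x')+D_c(x',x'')+O(1).
\end{equation}

\subsection{Functions which calibrate a common strip}

The following lemma is a case of Bates' version of Sard's theorem \cite{Bat}. Arguments of this kind were used for Aubry sets in \cite{FFR} and for sets of axes in \cite{IK}.

\begin{lemma}\label{lem:sard}
Let $f_1,f_2$ be $1$-Lipschitz, and let $K$ be the set of midpoints of segments of length $2$ calibrated by both. Then $(f_1-f_2)(K)$ has measure zero.
\end{lemma}

\begin{proof}
Put $w=f_1-f_2$ and let $\gamma|_{[-1,1]}$ be such a segment. Then $w$ is constant on it, and
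\begin{equation}\label{eq:squeeze}
 f_j(\gamma(1))-d(\cdot,\gamma(1))\le f_j\le f_j(\gamma(-1))+d(\gamma(-1),\cdot).
\end{equation}
So $|w(x')-w(x)|\le C\,d(x,x')^2$ for $x\in\gamma[-\frac12,\frac12]$ and all $x'$. There are countably many smooth discs such that every segment of length one meets one of them. Thus it suffices to show that $w(K')$ is null when $K'\subset\bR^2$ is compact and $|w(x')-w(x)|\le C|x'-x|^2$ on $K'$.

This bound shows that null subsets of $K'$ have null image. Fix $N$ and consider a disc of small radius $r$ centered at a density point of $K'$. Any two points of $K'$ in it are joined by a chain in $K'$ with $N$ steps of length at most $3r/N$. So $w$ oscillates by at most $9Cr^2/N$ on that part of $K'$. By Vitali's covering theorem, $w(K')$ has measure $O(1/N)$.
\end{proof}

\begin{proposition}\label{prop:strip}
Let $f_1,f_2$ have periods $c_1,c_2\in(-1,1)$. Let $\gamma_0,\gamma_1$ be rays with the same endpoint, each of finite defect for both functions. Assume that either
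\[
 \text{\rm(a)}\ \ \gamma_1=z\gamma_0\qquad\text{or}\qquad\text{\rm(b)}\ \ c_1=c_2 .
\]
Then $f_1-f_2$ has the same limit along $\gamma_0$ and along $\gamma_1$.
\end{proposition}

We first record a consequence of case (a). It will be used in the proof of case (b) only.

\begin{lemma}\label{lem:unique}
Each $\gamma_v$ has a unique momentum $\mom(v)$. The function $\mom$ is continuous and flow-invariant, and $\mom(-v)=-\mom(v)$.

Suppose that a sequence of segments with lengths tending to infinity has bounded defect for functions whose periods $c_n$ lie in a compact subset of $(-1,1)$. Then their momenta are $c_n+o(1)$.
\end{lemma}

\begin{proof}
If $f_1$ and $f_2$ calibrate $\gamma$, the values of $f_1-f_2$ on $z\gamma$ and on $\gamma$ differ by $c_1-c_2$. So $c_1=c_2$ by case (a). Continuity follows since \eqref{eq:mom} is closed, and replacing $f$ by $-f$ shows that $\mom$ is odd.

The given segments contain subsegments whose lengths tend to infinity and whose defects tend to zero. Move their midpoints into a compact set by $\Gamma$ and pass to a subsequence. The limit geodesic has as a momentum both $\lim c_n$ and the limit of the momenta.
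\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strip}]
Put $w=f_1-f_2$. The functions $f_j(\gamma_i(s))-s$ are bounded and nonincreasing, so $w$ has a limit $w_i$ along $\gamma_i$.

\smallskip\noindent\emph{Step 1: closing the rays.}
Choose $s_n\in\bR$ and $k_n\in\bZ$ such that $d(\gamma_0(n),z^{k_n}\gamma_1(s_n))$ is bounded. In case (a) take $s_n=n$ and $k_n=0$. Choose $g_n\in\Gamma$ and a subsequence along which $g_n\dot\gamma_0(n)$ and $g_nz^{k_n}\gamma_1(s_n)$ converge, and along which
\[
 f_j\circ g_n^{-1}-f_j(\gamma_0(n))\to F_j\qquad\text{locally uniformly}.
\]
Take pairs $n<n'$ in this subsequence with $n\to\infty$ and $T=n'-n\to\infty$. All terms $o(1)$ refer to this limit. Put
\[
 h=g_{n'}^{-1}g_n,\quad h_k=hz^k,\quad l=k_n-k_{n'},\quad x_0=\gamma_0(n),\quad x_1=\gamma_1(s_n).
\]
Then $hx_0$ is $o(1)$-close to $\gamma_0(n')$, and $h_lx_1$ is $o(1)$-close to $\gamma_1(s_{n'})$. The difference of two functions of the same period is $z$-invariant, so
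\begin{equation}\label{eq:shift}
 f_j(h_kx)-f_j(x)=T+c_jk+o(1),
\end{equation}
uniformly for $k\in\bZ$ and for $d_B(x,x_0)$ bounded.

From now on $k$ lies between $0$ and $l$. In case (a) this means $k=0$, so in both cases $T_k=T+c_jk$ does not depend on $j$. By \eqref{eq:shift}, $d_h(x_0)=T_0+o(1)$ and $d_{h_l}(x_1)=T_l+o(1)$. By convexity, $\ell(h_k)\le T_k+o(1)$. Let $\varepsilon\to0$ sufficiently slowly and put
\[
 U_k=\{d_{h_k}<T_k+\varepsilon\}.
\]
These sets are nonempty and path connected, with $x_0\in U_0$ and $x_1\in U_l$.

\smallskip\noindent\emph{Step 2: the sets $U_k$ project near a line.}
The isometry $h$ carries longer and longer pieces of $\gamma_0$ around time $n$ close to the corresponding pieces around time $n'$. So $h$ acts on $B$ with translation length tending to infinity, and its axis $L\subset B$ passes at bounded distance from $x_0$. Write $D=D_{c_1}$. For $x\in U_k$,
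\[
 D(x,hx)\le T-c_1t(h)+\varepsilon\le D(x_0,hx_0)+o(1),
\]
where the second inequality comes from \eqref{eq:shift}. Let $e$ lie over the point of $L$ nearest to $x$. The hyperbolic segment from $x$ to $hx$ passes near $e$ and then near $he$, so \eqref{eq:add} gives
\[
 D(x,hx)\ge D(e,he)+d_B(x,L)/C-C .
\]
Also by \eqref{eq:add}, $D(e,he)$ varies by a bounded amount as $e$ moves over $L$. Hence $d_B(x,L)\le C$.

\smallskip\noindent\emph{Step 3: intermediate values.}
Fix a large $R$ and let $V_k=\{x\in U_k\colon d_B(x,x_0)<R\}$. For $x\in U_k$ let $\sigma_x$ be the broken geodesic through the points $h_k^ix$, $i\in\bZ$. It lies in $U_k$, so by Step 2 it meets $V_k$.

By \eqref{eq:shift}, a period of $\sigma_x$ which starts at bounded $d_B$-distance from $x_0$ has defect $o(1)$ for $f_1$ and $f_2$. In particular it projects near the hyperbolic segment from $x_0$ to $hx_0$, so the later periods are far from $x_0$. Thus any two points of $\sigma_x\cap V_k$ lie in one such period, and $w$ is constant up to $o(1)$ on $\sigma_x\cap V_k$. Since $\sigma_x$ depends continuously on $x$ and $U_k$ is connected, all gaps of the set $w(V_k)$ have length $o(1)$.

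In case (b), consecutive sets $V_k$ and $V_{k+1}$ intersect. Indeed, take $x\in V_k$ on an axis of $h_k$. The segment $[x,h_{k+1}x]$ has $f_1$-defect at most $3$, so its momentum is $c_1+o(1)$ by Lemma~\ref{lem:unique}. By \eqref{eq:mom},
\[
 d_{h_{k+1}}(x)\le\ell(h_k)+c_1+o(1)<T_{k+1}+\varepsilon .
\]
So in both cases all gaps of $w(\bigcup_kV_k)$ have length $o(1)$. This set contains $w(x_0)=w_0+o(1)$ and $w(x_1)=w_1+o(1)$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $a$ lie between $w_0$ and $w_1$, and choose $x\in\bigcup_kV_k$ with $w(x)=a+o(1)$. It is the midpoint of a piece of $\sigma_x$ of length $2$ with defect $o(1)$ for both functions. Move $x$ into a fixed compact set by an element $g_nz^i$ and pass to a limit. We obtain the midpoint of a segment calibrated by $F_1$ and $F_2$ at which
\[
 F_1-F_2\in a-w_0+(c_1-c_2)\bZ .
\]
By Lemma~\ref{lem:sard} the set of such $a$ is null. Hence $w_0=w_1$.
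\end{proof}

\subsection{The invariant foliation}

The next result is item (i) of Theorem~\ref{thmB}.

\begin{theorem}\label{thm:foliation}
For each $(\xi,c)\in\partial B\times(-1,1)$ there is a function $f_{\xi,c}$ of period $c$ which calibrates all geodesics with endpoint $\xi$ and momentum $c$. It is unique up to a constant, and its differential has unit length and a Lipschitz constant independent of $(\xi,c)$. The map
\[
 q\colon S_x\setminus\{\pm Z\}\to\partial B\times(-1,1),\qquad q(v)=(v^+,\mom(v)),
\]
is a homeomorphism with inverse $(\xi,c)\mapsto df_{\xi,c}(x)$.
\end{theorem}

\begin{proof}
A limit of segments realizing $D_c(x,x')$, as $x'\to\xi$, is a ray with endpoint $\xi$. Its momentum is $c$ by Lemma~\ref{lem:unique}. Let $\gamma$ be any geodesic with these data. For every $x$, the segments $[x,z^k\gamma(s)]$ which approach the supremum \eqref{eq:sup} with $s\to\infty$ accumulate on a ray from $x$. This ray is calibrated by $f_\gamma$ and has endpoint $\xi$.

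Let $f_1,f_2$ be obtained in this way from two such geodesics. Let $\gamma_1,\gamma_2$ be their rays from $x$, and normalize $f_j(x)=0$. Given $s$, choose $s'$ and $k$ with $d(\gamma_1(s),z^k\gamma_2(s'))\le C$. Then
\[
 s=f_1(\gamma_1(s))\le s'+ck+C\le f_2(\gamma_1(s))+2C .
\]
So $\gamma_1$ has finite $f_2$-defect, and symmetrically for $\gamma_2$. The function $f_1-f_2$ is nondecreasing along $\gamma_1$ and nonincreasing along $\gamma_2$. By Proposition~\ref{prop:strip} it is constant along both. Hence $df_1(x)=df_2(x)$ wherever both exist, and $f_1-f_2$ is constant.

The resulting function $f_{\xi,c}$ calibrates every geodesic with data $(\xi,c)$, and one of these passes through each point. By \eqref{eq:squeeze} it is uniformly $C^{1,1}$. So $q$ is a continuous bijection with the stated inverse, and it is proper because $\mom$ is continuous.
\end{proof}

We normalize $f_{\xi,c}$ to vanish at a fixed base point and put $u_{\xi,c}=f_{\xi,c}-ct$, which is a function on $X$. Suppose that $x'$ is at bounded distance from $[x,\xi)$. The gradient ray from $x$ passes near $x'$ in $X$, so
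\begin{equation}\label{eq:uD}
 u_{\xi,c}(x')-u_{\xi,c}(x)=D_c(x,x')+O(1).
\end{equation}
Suppose in addition that the momentum $c$ of $[x,x']$ lies in a fixed compact subset of $(-1,1)$. By continuity of $q^{-1}$ and compactness of $M$,
\begin{equation}\label{eq:far}
 -d_x\,d(x,x')=df_{\xi,c}(x)+o(1)\qquad\text{uniformly as }d_B(x,x')\to\infty .
\end{equation}

\section{The level sets of the momentum}\label{sec:levels}

In this section $c\in(-1,1)$ is fixed and $f_\xi=f_{\xi,c}$.

\subsection{Bounded variation}

The following is the counterpart of the positivity of the cross ratio on a surface (compare \cite{Ota}). Geodesics in a three-manifold need not cross, but strips do.

\begin{proposition}\label{prop:BV}
For each compact $K\subset\tilde M$, the map $\xi\mapsto f_\xi$ is continuous and of bounded variation with values in $C^0(K)$.
\end{proposition}

\begin{proof}
Continuity follows from Theorem~\ref{thm:foliation}. The function $f^-_\eta=-f_{\eta,-c}$ has period $c$ and calibrates the geodesics of momentum $c$ which come from $\eta$. Let $\eta_\xi(x)\ne\xi$ be the backward endpoint of the gradient line of $f_\xi$ through $x$.

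For $\eta\ne\xi$, the function $f^-_\eta-f_\xi$ on $X$ does not increase if we follow the gradient of $f_\xi$ forward, or that of $f^-_\eta$ backward. Doing the first for a long time and then the second brings any point into a fixed compact set. So the function has a minimum $m_\eta(\xi)$. At a minimum point the two gradients agree, that is, $\eta_\xi(x)=\eta$. Conversely, by Proposition~\ref{prop:strip}, every point with $\eta_\xi(x)=\eta$ is a minimum point.

Let $[\eta_1,\eta_2]$ be an arc so short that $\eta_\xi(x)$ lies outside it for all $x\in K$ and all $\xi$ in it. Take $\eta_1<\xi<\xi'<\eta_2$ and $x\in K$. Along the gradient ray of $f_\xi$ from $x$, the point $\eta_{\xi'}$ avoids $\xi'$ and tends to $\xi$. So it equals $\eta_1$ at some point $x'$ of the ray, and
\[
 (f_\xi-f_{\xi'})(x)\le(f_\xi-f_{\xi'})(x')=m_{\eta_1}(\xi')-(f^-_{\eta_1}-f_\xi)(x')\le m_{\eta_1}(\xi')-m_{\eta_1}(\xi).
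\]
In the same way, $(f_{\xi'}-f_\xi)(x)\le m_{\eta_2}(\xi)-m_{\eta_2}(\xi')$. Hence $\osc_K(f_\xi-f_{\xi'})$ is at most the increment of $m_{\eta_1}-m_{\eta_2}$ from $\xi$ to $\xi'$. These increments telescope, and we may assume that $K$ contains the base point. Finitely many compact subarcs of such arcs cover $\partial B$.
\end{proof}

\subsection{Enclosed areas}

Fix a volume form $\vol$ on $M$, compatible with the product orientation of $B\times\bR$, and write $dm=d\nu_x\,d\!\vol(x)$. We normalize $m$ so that $\nu_x$ is three times the cone measure of the unit cotangent ball; in the Riemannian case this is the usual area. Orient $S_x$ as a boundary, and orient $\partial B$ so that $q$ preserves orientation.

Using an auxiliary Riemannian metric on $M$ and stereographic projection, identify $S_x\setminus\{-Z\}$ with the oriented complex plane. For a path $\beta$ in this plane, let $\Theta(\beta,v)$ be the increment of $\arg(\beta-v)/2\pi$. If $\beta$ is closed and Lipschitz, Stokes' theorem in $T_x^*\tilde M$ gives
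\begin{equation}\label{eq:stokes}
 \int_{S_x}\Theta(\beta,v)\,\iota_v\!\vol\ d\nu_x(v)=\frac12\oint\beta\wedge\dot\beta\,dr .
\end{equation}

Let $\Phi=(\varphi_r)$ be a path of functions with unit differential, different from $-Z$, on an open subset of $\tilde M$. Assume that it is continuous in $C^1$ and of bounded variation in $C^0$. It defines paths $\beta_x(r)=d\varphi_r(x)$ and, by a Stieltjes integral in $r$, a continuous $1$-form
\[
 \lambda_\Phi=\int d\varphi_r\cdot d_r\varphi_r .
\]
If $\Phi$ is smooth, then $\int\beta_x\wedge\dot\beta_x\,dr=-d\lambda_\Phi$.

\begin{definition}
The path $\Phi$ is \emph{admissible} if there are Lipschitz paths $\beta_x^n$, with the same endpoints as $\beta_x$, such that $\Theta(\beta^n_x,v)\to\Theta(\beta_x,v)$ in $L^1_{\rm loc}(m)$ and $\int\beta^n_x\wedge\dot\beta^n_x\,dr\to-d\lambda_\Phi$ as distributions.
\end{definition}

In this case $d\lambda_\Phi\in L^1_{\rm loc}$, by \eqref{eq:stokes}. If the paths $\beta_x$ of finitely many admissible $\Phi_i$ form a loop, then
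\begin{equation}\label{eq:area}
 \int_{S_x}\Theta(\text{loop},v)\,\iota_v\!\vol\ d\nu_x(v)=-\frac12\sum_i d\lambda_{\Phi_i}.
\end{equation}

Green's formula is known for Jordan curves of finite $r$-variation with $r<2$ \cite{BG}. Our curves are exactly at the exponent $2$. For a planar path $\beta$ let $V(\beta)$ be the supremum of $\sum_j(\diam\beta(I_j))^2$ over families of non-overlapping intervals.

\begin{lemma}\label{lem:planar}
Let $\beta$ be a simple planar arc, and let $n(v)$ be the winding number of the loop formed by $\beta$ and its chord. Then the integral of $|n|$ over the complement of the loop is at most $C\,V(\beta)$.
\end{lemma}

\begin{proof}
Let $a,b$ be the endpoints and let $\rho$ be the distance to $\{a,b\}$. Let $\theta$ be a continuous branch of $\arg\frac{\beta-a}{\beta-b}$ on the open arc. For $j\in\bZ$ let $\rho_j$ be the supremum of $\rho\circ\beta$ on $\{2\pi j\le\theta<2\pi(j+1)\}$, or zero if this set is empty.

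If $\rho_j>0$, start at a time in this set at which $\rho\circ\beta\ge\rho_j/2$, and stop when $\beta$ has moved a distance $\rho_j/4$. Meanwhile $\theta$ changes by at most $\pi/3$. So the intervals obtained for indices of equal parity are disjoint, and $\sum\rho_j^2\le32V(\beta)$.

Given $v$, take a half-line from $v$ along which the distances to $a$ and $b$ increase. It misses the chord, so $n(v)$ is its intersection number with $\beta$. Pass to the covering of the Riemann sphere minus $\{a,b\}$ given by $\log\frac{\cdot-a}{\cdot-b}$. Each lift of the open arc is a properly embedded line in the plane. So it has intersection number $0$ or $\pm1$ with a fixed lift of the half-line. Along the half-line we have $\rho\ge\rho(v)$, and the argument varies by at most $\pi$. Hence
\[
 |n(v)|\le2\,\#\{j\colon\rho_j\ge\rho(v)\},
\]
and $\int|n|\le4\pi\sum\rho_j^2$.
\end{proof}

\begin{proposition}\label{prop:horizontal}
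For every arc $I\subset\partial B$, the path $(f_\xi)_{\xi\in I}$ is admissible. Moreover, $m\{\mom=c\}=0$.
\end{proposition}

\begin{proof}
We work in a coordinate ball. By Proposition~\ref{prop:BV} we can parametrize $I$ so that $s\mapsto f_s$ is Lipschitz in $C^0$. Interpolation with the $C^{1,1}$ bound gives, on a smaller ball,
\[
 |df_s-df_{s'}|\le C|s-s'|^{1/2}.
\]
Let $(s,x)$ be a Lebesgue point of $\partial_sf$ and of the Hessian of $f$, with respect to parabolic cylinders. The functions
\[
 (\tau,\zeta)\mapsto r^{-2}\big(f_{s+r^2\tau}(x+r\zeta)-f_s(x)-r\,df_s(x)\zeta\big)
\]
are uniformly Lipschitz in $\tau$ and $C^{1,1}$ in $\zeta$. As $r\to0$ they converge, together with their $\zeta$-derivatives, to the sum of a linear function of $\tau$ and a quadratic form in $\zeta$. Hence, for almost every $(s,x)$,
\[
 df_{s'}(x)-df_s(x)=o(|s'-s|^{1/2}).
\]

Now partition $I$ into intervals $I_i$ and put $\beta_x(s)=df_s(x)$. The sum $\sum_iV(\beta_x|_{I_i})$ is bounded. For almost every $x$ it tends to zero with the mesh. To see this, use Egorov's theorem to make the last estimate uniform outside a set of parameters of small measure. Apply it on intervals which meet the good set, and apply the H\"older bound on the others. In particular, the image of $\beta_x$ has zero area for almost every $x$.

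The arcs $\beta_x$ are simple, by Theorem~\ref{thm:foliation}. Let $\beta_x^n$ be the inscribed polygons. Lemma~\ref{lem:planar} and dominated convergence give the convergence of $\Theta$. Finally, if $f_i$ are the functions at the partition points, then $\int\beta^n_x\wedge\dot\beta^n_x$ differs by $O(\sum_iV(\beta_x|_{I_i}))$ from
\[
 \sum_idf_i\wedge df_{i+1}=-d\sum_i(f_{i+1}-f_i)\,df_i ,
\]
and the last sum converges uniformly to $\lambda_\Phi$.
\end{proof}

\section{The flux of a box}\label{sec:flux}

Fix $J=[c_1,c_2]\subset(-1,1)$. For an arc $I\subset\partial B$ consider the $2$-form
\[
 W_I(x)=\int_{\{v\in S_x\colon q(v)\in I\times J\}}\iota_v\!\vol\ d\nu_x(v).
\]
It is bounded and $z$-invariant, and it is closed because $q$ and $m$ are flow-invariant. We want to compute it by \eqref{eq:area}. Proposition~\ref{prop:horizontal} deals with two sides of the box $I\times J$, and we now replace the other two. The resulting relation between linking numbers of geodesics and double integrals over curves is in the spirit of Banchoff and Pohl \cite{BP}.

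\subsection{Connectors}

\begin{definition}
Let $x\in\tilde M$, $\xi\in\partial B$ and $f_j=f_{\xi,c_j}$. Choose $a\in B$ at distance $T$ from $x$ and within distance $R$ of $[x,\xi)$. Choose $o_j=(a,r_j)$ such that $[x,o_j]$ has $f_j$-defect at most $R$, and let $\sigma_j$ be the gradient ray of $f_j$ from $o_j$. The \emph{connector} $\cC$ of \emph{depth} $T$ is the curve which comes in along $\sigma_1$, follows the axis from $o_1$ to $o_2$, and leaves along $\sigma_2$.
\end{definition}

For large $R$, connectors of every depth exist. We keep $R$ fixed, let constants depend on it, and take $T$ large. After enlarging $R$, one connector serves for all $x$ in a bounded set. To $\cC$ we associate the three paths of functions
\[
 s-d(\cdot,\sigma_1(s)),\qquad\varphi_r=-d(\cdot,(a,r)),\qquad s-d(\cdot,\sigma_2(s)),
\]
where $s$ runs from $\infty$ to $0$, then $r$ from $r_1$ to $r_2$, and then $s$ from $0$ to $\infty$. Let $\lambda_\cC$ be the sum of their $1$-forms.

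The first and the third path are monotone in $s$. By Lemma~\ref{lem:unique} and \eqref{eq:far}, they converge in $C^1$ to $f_j$ plus a constant as $s\to\infty$. The associated path in $S_x$ consists of the directions from $x$ to the points of $\cC$, and joins $df_1(x)$ to $df_2(x)$.

Every segment from $x$ to $\cC$ has length at most $C$ times the $d_B$-distance between its ends. A geodesic with momentum near $\pm1$ is everywhere nearly tangent to $\pm Z$, so the momenta of these segments stay away from $\pm1$. We can therefore fix two small round caps about $\pm Z$ which miss all our paths and the set $\{\mom\in J\}$. Let $S'_x$ be the closure of the complement of the caps.

For $v\in S_x$, the \emph{curtain} of $v$ is the surface swept out by the half-axes which descend from the points of $\gamma_v[0,\infty)$.

\begin{lemma}\label{lem:curtain}
Let $v\in S_x'$, and let $\Lambda$ be a closed geodesic polygon which avoids the rays from $x$ tangent to $v$ and to $-Z$. The winding number about $v$ of the directions from $x$ to $\Lambda$ is, up to sign, the intersection number of $\Lambda$ with the curtain of $v$.

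A side of $\Lambda$ whose momentum is bounded away from $\pm1$ contributes at most $C\lceil L\rceil$, where $L$ is the length of its part within $d_B$-distance $1$ of $\gamma_v[0,\infty)$.
\end{lemma}

\begin{proof}
Since $\exp_x$ is a homeomorphism, both numbers are the linking number of $\Lambda$ with the union of the two rays.

Cut the side and $\gamma_v$ into pieces of a small fixed length, and put them in general position by slightly moving the new vertices of $\Lambda$. Both curves project to quasi-geodesics, so at most $C\lceil L\rceil$ pairs of pieces have intersecting projections. It remains to bound the contribution of one pair.

The pieces are uniformly transverse to $Z$, so their projections are nearly straight. If the projections make a definite angle, they cross at most once. Otherwise both pieces are graphs over one coordinate of $B$ and solve the same second order equation. Their difference $\Delta$ has values in $\bR^2\setminus\{0\}$ and satisfies $|\Delta''|\le C(|\Delta|+|\Delta'|)$. We are counting, with signs, the passages of $\Delta$ through a half-axis. If $|\Delta'|\le|\Delta|$ throughout, then $\arg\Delta$ varies by a bounded amount. If not, then $\Delta'$ stays in a narrow cone because the pieces are short, and $\arg\Delta$ changes by at most $2\pi$.
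\end{proof}

Call $\xi\in\partial B$ \emph{tame} if $v\mapsto(v^+|\xi)_x$ is locally $m$-integrable on $\{|\mom|<1\}$. Gromov products have a logarithmic singularity, so by Fubini's theorem Lebesgue almost every $\xi$ is tame. Tameness is $G$-invariant. Put
\[
 e(x,\xi,T)=\int_{S'_x}\max\{(v^+|\xi)_x-T+C,\,0\}\,d\nu_x(v).
\]
For tame $\xi$ this tends to zero in $L^1_{\rm loc}$ as $T\to\infty$.

\begin{proposition}\label{prop:box}
Let $\xi$ be tame. As the depth tends to infinity, $-\frac12d\lambda_\cC$ converges in $L^1_{\rm loc}$ to a closed form $\Omega_\xi$ which does not depend on the connectors, and
\begin{equation}\label{eq:error}
 |\Omega_\xi+\tfrac12d\lambda_\cC|(x)\le C\,e(x,\xi,T)\qquad\text{almost everywhere}.
\end{equation}
If $I=[\xi,\xi']$ has tame endpoints and $\lambda_j$ is the $1$-form of the path $(f_{\eta,c_j})_{\eta\in I}$, then
\begin{equation}\label{eq:box}
 W_I=\Omega_{\xi'}-\Omega_\xi+\tfrac12d\lambda_2-\tfrac12d\lambda_1 .
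\end{equation}
\end{proposition}

\begin{proof}
We first show that the paths of a connector are admissible. The middle one is smooth. For a ray $\sigma=\sigma_j$, truncate the path at time $s$ and complete it by a chord. Only the $L^1$ convergence of $\Theta$ needs proof, and it suffices to find an integrable bound independent of $s$.

For $v\in S'_x$, apply Lemma~\ref{lem:curtain} to the triangle with vertices $x$, $\sigma(0)$ and $\sigma(s)$, with a tiny corner at $x$ cut off. The two radial sides do not contribute to $\Theta$, and the corner contributes a bounded amount to both counts. All sides project near $[x,\xi)$, so
\[
 |\Theta|\le C\big(1+(v^+|\xi)_x\big).
\]
On each cap $\Theta$ varies by at most $1$, and the boundary of the cap contains a vector whose endpoint is far from $\xi$. So $\Theta$ is bounded on the caps. This proves admissibility.

Now take connectors $\cC,\cC'$ for $\xi,\xi'$, of depths $T,T'$. Use them in place of the sides $\{\xi\}\times J$ and $\{\xi'\}\times J$ of the box. We claim that the winding number $N(v)$ of the resulting loop satisfies
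\begin{equation}\label{eq:wind}
 \int_{S_x}|N-1_{I\times J}\circ q|\,d\nu_x\le C\,e(x,\xi,T)+C\,e(x,\xi',T').
\end{equation}
Both functions vanish on the caps. Let $v\in S'_x$ be a generic vector, so that $v^+\ne\xi,\xi'$. Shortcut each connector by passing from $\sigma_1$ to $\sigma_2$ very far out, along a bounded segment and a piece of an axis. For a sufficiently distant shortcut, the $q$-image of the new loop is homotopic to the boundary of $I\times J$ in the complement of $q(v)$. Its winding number is therefore $1_{I\times J}(q(v))$.

Each connector differs from its shortcut by a closed polygon, of which only the sides on $\sigma_1$ and $\sigma_2$ meet the curtain of $v$. These sides project near the part of $[x,\xi)$ beyond distance $T-C$. The ray $\gamma_v$ leaves a neighborhood of $[x,\xi)$ before distance $(v^+|\xi)_x+C$. So Lemma~\ref{lem:curtain} gives \eqref{eq:wind}.

By \eqref{eq:area} and \eqref{eq:wind},
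\[
 \big|W_I+\tfrac12d(\lambda_1+\lambda_{\cC'}-\lambda_2-\lambda_\cC)\big|\le C\,e(x,\xi,T)+C\,e(x,\xi',T').
\]
The two connectors can be chosen independently. Comparing two choices of $\cC$ and letting $T'\to\infty$ shows that the forms $d\lambda_\cC$ are a Cauchy family. This yields \eqref{eq:error} and \eqref{eq:box}.
\end{proof}

Being independent of all choices, $\Omega_\xi$ is $\Gamma$-equivariant. In particular it is $z$-invariant.

\subsection{Stream functions}

The \emph{fiber integral} of a $2$-form $\Omega$ on $\tilde M$ is the $1$-form $\int_0^1\Omega(\cdot,Z)\,dt$ on $B$. If $\lambda$ is continuous and $d\lambda\in L^1_{\rm loc}$, the fiber integral of $d\lambda$ is
\begin{equation}\label{eq:fiber}
 d\int_0^1\lambda(Z)\,dt-(z^*\lambda-\lambda)|_{t=0}.
\end{equation}
If $\Omega$ is closed and $z$-invariant, its fiber integral has a primitive, which we call a \emph{stream function}. Let $\psi_I$ and $\chi_\xi$ be stream functions of $W_I$ and $\Omega_\xi$. For disjoint arcs $I_i$, the sum $\sum|d\psi_{I_i}|$ is uniformly bounded. So, if we normalize at a base point, $I\mapsto\psi_I(y)$ is a signed measure whose variation is locally bounded in $y$.

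Let $\theta_y$, $y\in B$, be the translates of a smooth rotationally symmetric nonnegative $2$-form of integral one, supported in the unit disc about $y$. For a function $F$ on $X$ or on $B$ put
\[
 \bar F(y)=\int_XF\,\theta_y\wedge dt .
\]
The forms $\lambda_j$ are $z$-invariant. Writing $u=u_{\eta,c_j}$, we have
\[
 \int_0^1\lambda_j(Z)\,dt=c_j\int_0^1(u_{\xi',c_j}-u_{\xi,c_j})\,dt+\int_0^1\!\!\int_I\partial_tu\cdot d_\eta u\ dt .
\]
The last term is a measure in $I$. It does not depend on the normalization of $u$, because $\int_0^1\partial_tu\,dt=0$, and hence it is $G$-equivariant. So \eqref{eq:box} becomes
\begin{equation}\label{eq:stream}
 \bar\psi_{[\xi,\xi')}(y)=H(y,\xi')-H(y,\xi)+\kappa_y[\xi,\xi')
\end{equation}
up to a term independent of $y$. Here $\kappa_y$ is a bounded equivariant family of signed measures on $\partial B$, and
\begin{equation}\label{eq:H}
 H(\cdot,\xi)=\bar\chi_\xi+\tfrac12\big(c_2\bar u_{\xi,c_2}-c_1\bar u_{\xi,c_1}\big).
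\end{equation}
We use \eqref{eq:stream} to extend $H$ to all $\xi\in\partial B$, and normalize it to vanish at a base point of $B$. Then $H$ is continuous in $y$ and of bounded variation in $\xi$, locally uniformly, and its increments in $y$ are $G$-equivariant.

For a smooth foliation one would expect $H$ to agree with $\int_J\bar u_{\xi,c}\,dc$ up to terms with bounded increments. The following weaker statement is enough for us.

\begin{proposition}\label{prop:sublinear}
Let $E(y,\xi)=H(y,\xi)-\int_J\bar u_{\xi,c}(y)\,dc$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $y,y',\xi$,
\begin{equation}\label{eq:sublinear}
 |E(y,\xi)-E(y',\xi)|\le\varepsilon\,d_B(y,y')+C_\varepsilon .
\end{equation}
\end{proposition}

\begin{proof}
We write $[F]=F(y')-F(y)$ and $T=d_B(y,y')$. The function $E$ has bounded increments over bounded distances. Since triangles in $B$ are thin, it suffices to show $[E]=o(T)$, uniformly, when $y'\in[y,\xi)$. By equivariance we may keep $y'$ in a compact set.

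\smallskip\noindent\emph{Step 1: reduction to a fixed tame point.}
Fix two tame points. Seen from $y'$, one of them, say $\xi_0$, makes a definite angle with the direction of $y$. Let $I$ be the arc between $\xi$ and $\xi_0$ which avoids that direction. We claim that $[\bar\psi_I]$ is bounded.

Take a $1$-form $\omega$ on $B$, supported near the segment from $y$ to $y'$, with $d\omega=\theta_{y'}-\theta_y$. Then
\[
 [\bar\psi_I]=\int_B\omega\wedge d\psi_I=\int_{\{v\in T_1X\colon q(v)\in I\times J\}}\omega(v)\,dm .
\]
A geodesic which ends in $I$ and meets the support of $\omega$ passes at bounded distance from $y'$. These geodesics have bounded total measure in the space of orbits of $T_1X$. Moreover, the integral of $\omega$ along each of them is bounded. Indeed, along a hyperbolic geodesic it is at most $1$ in absolute value, by Stokes' theorem. The homotopy from our geodesic to the hyperbolic one sweeps out a bounded area, counted with multiplicity, in the support of $d\omega$. This proves the claim.

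By \eqref{eq:uD}, $[\bar u_{\xi,c}]-[\bar u_{\xi_0,c}]$ is bounded as well. So by \eqref{eq:stream} we may replace $\xi$ by $\xi_0$. From now on $\xi=\xi_0$, the point $y'$ is at bounded distance from $[y,\xi)$, and we write $u_c=u_{\xi,c}$ and $f_j=f_{\xi,c_j}$.

\smallskip\noindent\emph{Step 2: the fiber integral of a connector.}
Let $\cC$ be a connector for $((y_*,0),\xi)$ with integer heights $r_1,r_2$. The following estimates hold on a bounded neighborhood of $(y_*,0)$, uniformly in $y_*$, as the depth tends to infinity.

Along the path associated to $\sigma_j$, the functions have bounded total variation and their differentials are $df_j+o(1)$. So this path contributes to $\lambda_\cC$ a constant multiple of $df_j$, which is exact, plus $o(1)$.

Let $c(k)$ be the momentum of the segment from $(y_*,0)$ to $(a,k)$. By Lemma~\ref{lem:unique} and \eqref{eq:far}, we have $c(r_j)=c_j+o(1)$, and $d\varphi_r=df_{\xi,c(k)}+o(1)$ when $|r-k|$ is bounded. Since $\varphi_{k+1}\circ z=\varphi_k$, it follows that $\varphi_{k+1}-\varphi_k=-c(k)+o(1)$. Therefore
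\begin{equation}\label{eq:cell}
 \int_k^{k+1}d\varphi_r\,\partial_r\varphi_r\,dr=-c(k)\,df_{\xi,c(k)}+o(1).
\end{equation}
Let $\lambda$ be the $1$-form of the middle path. Pulling back by $z$ shifts the range of $r$ by $-1$, so \eqref{eq:cell} gives $z^*\lambda-\lambda=c_2df_2-c_1df_1+o(1)$. Define a function on $B$ near $y_*$ by
\[
 Q_\cC=\int_0^1\lambda(Z)\,dt+c_2^2r_2-c_1^2r_1 .
\]
By \eqref{eq:fiber}, the fiber integral of $-\frac12d\lambda_\cC$ is
\begin{equation}\label{eq:local}
 -\tfrac12\,d\big(Q_\cC+c_1u_{c_1}(\cdot,0)-c_2u_{c_2}(\cdot,0)\big),
\end{equation}
up to an error $o(1)$ when tested against forms bounded in $C^1$. By \eqref{eq:cell}, changing $r_1$ and $r_2$ by bounded integers changes $Q_\cC$ only by $o(1)$.

\smallskip\noindent\emph{Step 3: summation along the segment.}
Let $a\in[y',\xi)$ be at distance $T$ from $y'$. Divide the segment from $y$ to $y'$ into equal parts by points $y_0,\dots,y_N$, with $N=\lceil T\rceil$. The gradient ray of $f_j$ from $(y,0)$ passes at bounded distance from points $(y_i,n_{ij})$ and $(a,n_j)$ with integer heights. The heights $r_j=n_j-n_{ij}$ define a connector $\cC_i$ for $((y_i,0),\xi)$, with a uniform $R$ and with depth $T_i\in[T-C,2T]$. They change by a bounded amount from $i$ to $i+1$.

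Consider the integral of $e(x,\xi,T_i)$ over a bounded neighborhood of $(y_i,0)$. The geodesics which contribute to it pass near $y'$, and for them
\[
 (v^+|\xi)_{y_i}-T_i=(v^+|\xi)_{y'}-T+O(1).
\]
They spend a bounded time near $y_i$, and the flow preserves $m$ on $T_1X$. So the integral is at most
\[
 C\int\max\{(v^+|\xi)_{y'}-T+C,\,0\}\,dm ,
\]
taken over a fixed compact subset of $\{|\mom|<1\}\subset T_1X$. As $\xi$ is tame, this is $o(1)$ uniformly in $i$.

By \eqref{eq:error}, we may thus compute $\bar\chi_\xi(y_{i+1})-\bar\chi_\xi(y_i)$ from \eqref{eq:local} with an error $o(1)$. Summing over $i$ gives
\begin{equation}\label{eq:sum}
 [\bar\chi_\xi]=-\tfrac12\big(\bar Q_{\cC_N}(y')-\bar Q_{\cC_0}(y)\big)+\tfrac12\big(c_2[\bar u_{c_2}]-c_1[\bar u_{c_1}]\big)+o(T).
\end{equation}

\smallskip\noindent\emph{Step 4: the size of $Q$.}
Let $y_*$ be $y$ or $y'$, let $\cC$ be the corresponding connector, and put
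\[
 S(k)=d\big((y_*,0),(a,k)\big),\qquad D(c)=\min_k\,(S(k)-ck)=D_c\big((y_*,0),(a,0)\big).
\]
By \eqref{eq:mom}, $c(k)$ is a subgradient of $S$ at $k$. So $c(k)$ is nondecreasing, and $-D'\in[k,k+1]$ between $c(k)$ and $c(k+1)$. Summation by parts gives
\[
 -2\int_{c(r_1)}^{c(r_2)}cD'(c)\,dc=c(r_2)^2r_2-c(r_1)^2r_1-\sum_{k=r_1}^{r_2-1}c(k)^2+O(1),
\]
with the usual sign convention if $r_2<r_1$. Here $|r_j|\le CT$, $|D'|\le CT$ and $c(r_j)=c_j+o(1)$. By \eqref{eq:cell} we obtain
\[
 \bar Q_\cC(y_*)=-2\int_JcD'(c)\,dc+o(T)=2\int_JD(c)\,dc-2\big(c_2D(c_2)-c_1D(c_1)\big)+o(T).
\]
By \eqref{eq:uD}, moving $y_*$ from $y$ to $y'$ changes $D(c)$ by $-[\bar u_c]+O(1)$. Substituting in \eqref{eq:sum},
\[
 [\bar\chi_\xi]=\int_J[\bar u_c]\,dc-\tfrac12\big(c_2[\bar u_{c_2}]-c_1[\bar u_{c_1}]\big)+o(T).
\]
By \eqref{eq:H} this says that $[E]=o(T)$.
\end{proof}

\section{The distribution of the momentum}\label{sec:law}

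\subsection{A pairing}

Call a function $F(x,\xi)$ on $X\times\partial B$ a \emph{cocycle} if $F(gx,g\xi)-F(x,\xi)$ does not depend on $x$, for every $g\in G$. Call it \emph{invariant} if this difference vanishes. Examples of cocycles are $H$, $E$, and
\[
 u_c(x,\xi)=u_{\xi,c}(x),\qquad b_c(y,\xi)=\bar u_{\xi,c}(y).
\]
The difference $u_c-b_c$ is invariant. The cocycle $b_c$ is smooth in $y$, and its derivatives are continuous and of bounded variation in $\xi$.

Choose $\varrho\in C_c^\infty(B)$ with $\sum_{g\in G}\varrho\circ g=1$. For a cocycle $F$ with continuous differential $dF$ in $x$, and a locally bounded family $\mu=(\mu_x)$ of signed measures on $\partial B$, put
\[
 \langle F,\mu\rangle=\int_X\int_{\partial B}(d\varrho\wedge dF\wedge dt)\,d\mu_x(\xi).
\]

\begin{lemma}\label{lem:pairing}
Let $b=b_c$.
\begin{enumerate}
\item[(i)] $\langle F,\mu\rangle=0$ if $\mu$ is independent of $x$ or is $G$-equivariant.
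\item[(ii)] $\langle F,d_\xi b\rangle=0$ if $F$ is invariant.
\item[(iii)] Let $E$ be a cocycle on $B\times\partial B$ which is continuous in $y$, is of bounded variation in $\xi$ locally uniformly, and satisfies \eqref{eq:sublinear}. Then $\langle b,d_\xi E\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product of $d\varrho$ with a $G$-invariant form has integral zero, since $\sum_gd(\varrho\circ g)=0$. This gives the second case of (i), and the first case is Stokes' theorem. Item (ii) follows in the same way after moving $d$ from $F$ to $d_\xi b$.

For (iii), integration by parts in $\xi$ gives
\[
 \langle b,d_\xi E\rangle=-\int_B\int_{\partial B}E\ d\varrho\wedge d_\xi(db).
\]
By \eqref{eq:sublinear}, the function $E_\varepsilon(y,\xi)=\inf_{y'}\big(E(y',\xi)+\varepsilon d_B(y,y')\big)$ differs from $E$ by a bounded invariant Borel function. So we may replace $E$ by $E_\varepsilon$ in the integral. As $E_\varepsilon$ is $\varepsilon$-Lipschitz in $y$, moving $d$ from $\varrho$ to $E_\varepsilon$ shows that the integral is $O(\varepsilon)$.
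\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Item (i) is Theorem~\ref{thm:foliation}. For item (ii) put
\[
 A(c)=\int_{\{\mom>c\}\subset T_1M}p\,dm .
\]
Apply \eqref{eq:area} to the loop $(f_{\xi,c})_{\xi\in\partial B}$, whose winding number is the indicator function of $\{\mom>c\}$. If $\lambda$ is its $1$-form, then
\begin{equation}\label{eq:A}
 2A(c)=-\int_X\varrho\,dt\wedge d\lambda=\int_Xd\varrho\wedge\lambda\wedge dt=\langle u_c,d_\xi u_c\rangle=\langle b_c,d_\xi b_c\rangle .
\end{equation}
The last equality uses Lemma~\ref{lem:pairing} (i) and (ii).

Next let $J$ be a compact subinterval of $(-1,1)$. The functions $du_{v^+,c}(v)$ and $d\bar u_{v^+,c}(v)$ are defined on the invariant set $\{\mom\in J\}\subset T_1M$. They differ by the derivative along the flow of a bounded function. So, by the definition of the stream function and Stokes' theorem,
\[
 \int_{\{\mom\in J\}}\big(df_{v^+,c}(v)-c\,p(v)\big)\,dm=\int_B\varrho\int_{\partial B}db_c\wedge d\psi_{d\xi}=\langle b_c,\psi\rangle .
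\]
The family $\psi-\bar\psi$ is equivariant. By \eqref{eq:stream} and Lemma~\ref{lem:pairing} (i), the right-hand side equals $\langle b_c,d_\xi H\rangle$. Write this as an integral of $H$ against $d_\xi(db_c)$. By Proposition~\ref{prop:sublinear} and the proof of Lemma~\ref{lem:pairing} (iii), the part $E$ of $H$ contributes nothing to that integral. Hence
\[
 \int_{\{\mom\in J\}}\big(df_{v^+,c}(v)-c\,p(v)\big)\,dm=\int_J\langle b_c,d_\xi b_{c'}\rangle\,dc' .
\]

Let $J$ shrink to $c$. The integrand on the left is $(1+o(1))(1-\mom p)$, by Theorem~\ref{thm:foliation}. The integrand on the right is continuous in $c'$, as one sees by integrating by parts in $\xi$. By \eqref{eq:A}, the image under $\mom$ of the positive measure $(1-\mom p)\,m$ therefore has the finite derivative $2A(c)$ at every point of $(-1,1)$. It has no mass at $\pm1$, so it equals $2A(c)\,dc$. Since $\int p\,dm=0$,
\[
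 \int\Psi'(\mom)(1-\mom p)\,dm=2\int_{-1}^1\Psi'(c)A(c)\,dc=2\int\Psi(\mom)\,p\,dm .
\]
This is item (ii).

Taking $\Psi(c)=c$ gives $m(T_1M)=3\int_{-1}^1A(c)\,dc$. So for item (iii) it suffices to show that the function $\ell$ determines $A$. It determines $t(h)=\lim_{k\to\infty}(\ell(hz^k)-k)$. If $x$ lies over the axis of $h$ in $B$, then \eqref{eq:add} gives
\[
 D_c(x,hx)+O(1)=\lim_{n\to\infty}\frac{D_c(x,h^nx)}n=\inf_{n\ge1,\,k\in\bZ}\frac{\ell(h^nz^k)-c\,t(h^nz^k)}n .
\]
By the closing lemma for the hyperbolic surface $B/G$, any pair of points of $B$ is at bounded distance from such a pair $(x,hx)$. Now take two metrics with the same $\ell$, and use the same hyperbolic structure for both. Their functions $D_c$ differ by a bounded amount. By \eqref{eq:uD} and thinness of triangles, the difference of their cocycles $b_c$ and $b_c'$ has bounded increments. The expression
\[
 \langle b_c,d_\xi b'_c\rangle=\int_B\varrho\oint db_c\wedge d_\xi(db'_c)
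\]
is symmetric in $b_c$ and $b'_c$. So Lemma~\ref{lem:pairing} (iii), applied twice, shows that the two right-hand sides of \eqref{eq:A} agree up to the choice of orientations. Since $A>0$, the two functions $A$ coincide.
\end{proof}

\subsection{The Riemannian case}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $z$ generate the normal subgroup. After passing to a finite cover, $z$ is central and $M$ is orientable. The construction of $Z$, $t$ and $B$ in Section~\ref{sec:central} uses only that $z$ is central, and $B$ is a contractible surface. The kernel of the action of $\Gamma$ on $B$ is infinite cyclic. The quotient by this kernel acts properly and cocompactly, so it has a subgroup of finite index which acts freely. After a further finite cover, $M$ is thus an oriented circle bundle over a closed surface $\Sigma$ of positive genus, with a flat connection given by $dt$. Its Euler number vanishes, so $M=\Sigma\times S^1$.

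If $\Sigma$ is a torus, then $M$ is flat by \cite{BI}, and $z$ is a translation because $d_z$ is constant. Otherwise Theorem~\ref{thmB} applies after scaling. Normalize $m$ to be a probability measure. The metric is Riemannian, so by Archimedes' theorem $p$ is uniformly distributed on $[-1,1]$. Put
\[
 M_k=(2k+1)\int\mom^{2k}\,dm\le2k+1 .
\]
Item (ii) with $\Psi(c)=c^{2k+1}$, followed by H\"older's inequality, gives
\[
 M_k=(2k+3)\int p\,\mom^{2k+1}\,dm\le M_{k+1}^{(2k+1)/(2k+2)}.
\]
Since $M_0=1$, we get $\int p\,\mom\,dm=\frac13$ and $M_1\ge1$. By induction,
\[
 \log(2k+1)\ge\log M_k\ge\log M_1\cdot\prod_{j=1}^{k-1}\frac{2j+2}{2j+1}.
\]
The product grows like $\sqrt k$, so $M_1=1$. Therefore
\[
 \int(\mom-p)^2\,dm=\tfrac13-\tfrac23+\tfrac13=0,
\]
and $\mom=p$ by continuity.

Thus $dt(\dot\gamma)$ is constant along every geodesic, which means that the Hessian of $t$ vanishes. So $Z$ is parallel, and $\tilde M$ is the Riemannian product of $S=\{t=0\}$ with $\bR$. The surface $S$ is totally geodesic and hence has no conjugate points, and $z$ is a time map of the flow of $Z$.
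\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
By Theorem~\ref{thmA}, the flow on $\{p=c\}$ is an isometric circle extension of the geodesic flow of $S/G$, run at speed $\sqrt{1-c^2}$. Such an extension preserves the entropy of invariant measures. The geodesic flow of a closed surface of genus greater than one without conjugate points has positive entropy and a unique measure of maximal entropy \cite{CKW}. This gives (i).

For (ii), note that $\ell(h)^2=\ell_S(h)^2+t(h)^2$, where $\ell_S$ is the marked length spectrum of $S/G$. We saw above that $\ell$ determines $t(h)$, so it determines $\ell_S$. By \cite{CFF}, a nonpositively curved metric and a metric without conjugate points on $\Sigma$ with the same marked length spectrum are isometric by a map homotopic to the identity. The product of its equivariant lift with the identity of $\bR$ is a $\Gamma$-equivariant isometry.
\end{proof}

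\section*{Notations}

\begin{center}
\begin{tabular}{ll}
$z,\ Z,\ t,\ p=dt$ & central element, field of its axes, height, vertical speed\\
$\tilde M=B\times\bR\to X\to B$ & universal covering, quotient by $z$, space of axes\\
$\mom(v),\ v^+,\ q(v)$ & momentum, endpoint, and the pair $(v^+,\mom(v))$\\
$f_{\xi,c}=u_{\xi,c}+ct$ & function calibrating the geodesics with $q=(\xi,c)$\\
$\Theta,\ \lambda_\Phi$ & winding function, $1$-form of a path of functions\\
$W_I,\ \Omega_\xi$ & flux of the box $I\times J$, contribution of the side $\{\xi\}\times J$\\
$\psi_I,\ \chi_\xi$ & their stream functions
\end{tabular}
\end{center}

\end{document}
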